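# Crystallization at positive temperature for isotropic pair potentials with a weak oscillating tail

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct stable radial pair potentials whose continuum Gibbs states are periodic crystals at all sufficiently low positive temperatures. The crystal is triangular in $\mathbb R^2$ and face-centred cubic in $\mathbb R^3$. More generally, every summable hard-core potential with a unique lattice ground state crystallizes at positive temperature after an arbitrarily small radial perturbation. The perturbation is $O(|x|^{-(d+1)/2})$ and has a small continuous Fourier transform. We do not claim that it is absolutely integrable. The proof combines a Bishop–Phelps type construction with a rigidity theorem for powder diffraction patterns.

## 1. Introduction

### The problem and previous results

Can identical classical particles in $\mathbb R^d$, $d\ge2$, interacting through a pair potential that depends only on distance, form a periodic crystal at positive temperature? This is the existence form of the crystallization problem [BL]. To my knowledge no such potential was known. The closest results are the following.

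* **Zero temperature.** Lattice ground states are known for certain planar potentials [HR, Th], for band-limited oscillating potentials [Sü], and for sphere packings in dimensions 2, 3, 8 and 24 [FT, Ha, Vi, CK]. A lattice ground state does not imply a transition at positive temperature [Gö].
* **Positive temperature, other models.** One-dimensional jellium is periodic [Ku]. For $d\geq2$, orientational order [HMR, Au] and positional order [GT] are known in models whose Hamiltonian refers to a prescribed lattice or tessellation.
* **Positive temperature, radial pair potentials.** Two 2026 preprints [OA] construct potentials in $\mathbb R^3$ with integrable tails and a first-order transition. Their theorems concern a singularity of the free energy and do not assert symmetry breaking. Hard disks have a phase transition in the hyperbolic plane [BMP].

We answer the question affirmatively, using potentials with a slowly decaying oscillating tail.

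### Setting

Let $d\ge 2$ and $Q_n=[-n,n]^d$, and let $B_r$ be the closed ball of radius $r$ about $0$. Write $\hat u(k)=\int u(x)e^{-ik\cdot x}dx$.

Let $X$ be the space of sets $\omega\subset\mathbb R^d$ whose points are at mutual distance at least 1. It is compact and metrizable in the vague topology. Put $u*\omega(x)=\sum_{y\in\omega}u(x-y)$. A *state* is a probability measure on $X$. The stationary states form a compact convex set $\mathcal M$, and $\rho(\mu)\le\rho_{\max}$ denotes the density of $\mu\in\mathcal M$.

A *standard potential* is a continuous radial function $v$ with $v(x)=O(|x|^{-d-\sigma})$ for some $\sigma>0$. The hard core is built into $X$.

An *$\varepsilon$-tail* is a sum $w=\sum_jw_j$ of real radial Schwartz functions, with all $\hat w_j$ supported in one ball, such that
$$\sum_j\|\hat w_j\|_\infty\le\varepsilon,\qquad |w(x)|\le\varepsilon(1+|x|)^{-(d+1)/2}.$$
The potential $V=v+w$ is stable, by (3) below.

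Let $H(\omega)=\frac12\sum_{x\ne y}V(x-y)$. At temperature $T$ and chemical potential $\lambda$, the Gibbs measure $P_n$ has density proportional to $1_X\,e^{-(H(\omega)-\lambda|\omega|)/T}$ with respect to the unit Poisson process in $Q_n$. Let $\bar P_n$ be the law of $\omega-x$, where $x$ is independent and uniform in $Q_n$. A *bulk limit* is a limit point of $(\bar P_n)$. Bulk limits exist and are stationary.

A state is *Gibbs* if $W_\omega=\sum_jw_j*\omega$ converges locally uniformly almost surely and the Georgii–Nguyen–Zessin equation holds for all measurable $g\ge0$:
$$\mathbb E\sum_{x\in\omega}g(x,\omega\setminus x)=\int\mathbb E\Big[g(x,\omega)\,1_{\{\operatorname{dist}(x,\omega)\ge1\}}\,e^{(\lambda-v*\omega(x)-W_\omega(x))/T}\Big]dx.\tag{1}$$

A *ground state* of $(v,\lambda)$ minimizes $e_v-\lambda\rho$ on $\mathcal M$, where $e_v$ is the energy per unit volume. For a lattice $\Lambda\in X$, let $\mathcal G(\Lambda)$ be the set of stationary states carried by congruent copies of $\Lambda$.

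Let $L\in X$ be a lattice and $0<\varepsilon<1/6$. An *$(L,\varepsilon)$-crystal* is an $L$-invariant state such that:

* $B_\varepsilon$ contains a particle with probability at least $1-\varepsilon$;
* the mean number of particles per unit cell outside $L+B_\varepsilon$ is at most $\varepsilon$.

Its periods form a group contained in $L+B_{2\varepsilon}$, so that group is exactly $L$.

### Results

**Theorem 1.** Let $v$ be standard, and suppose the ground states of $(v,\lambda_0)$ are exactly $\mathcal G(\Lambda)$. For every $\varepsilon\in(0,1/6)$ there are an $\varepsilon$-tail $w$, a number $a\in(1,1+\varepsilon)$ and $T_0>0$ such that the following holds for $V=v+w$, all $0<T\le T_0$ and all $|\lambda-\lambda_0|\le T_0$.

Every bulk limit is a mixture of Gibbs states, each of which is a translate of an $(L,\varepsilon)$-crystal with $L$ congruent to $a\Lambda$. In particular, translation and rotation symmetry are both broken, and there are uncountably many ergodic Gibbs states.

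**Corollary 2.** Let $\Lambda$ be the triangular, face-centred cubic, $E_8$ or Leech lattice, scaled to minimal distance 1. Put $p=2,2,2,4$ respectively. For all $\varepsilon,\lambda_0>0$, the hypothesis of Theorem 1 holds for
$$v(x)=\varepsilon e^{-|x|}\sin^2(\pi p|x|^2/2).$$
Thus hard spheres in dimensions 2, 3, 8 and 24 crystallize after an arbitrarily small radial perturbation.

Translation symmetry can be broken without knowing the ground states.

**Theorem 3.** Let $v$ be any standard potential with $\min_{\mathcal M}(e_v-\lambda_0\rho)<0$. For every $\varepsilon>0$ there are an $\varepsilon$-tail $w$ and $T_0>0$ with the following property. For $0<T\le T_0$ and $|\lambda-\lambda_0|\le T_0$, every bulk limit $\mu$ of $v+w$ has an event $A$ of positive probability such that $\mu(\cdot\mid A)$ is Gibbs and is not translation invariant.

**Scope.** The tail is not explicit. It is small in the stated norms, but $w/T$ need not be small. Crystallization for absolutely integrable radial potentials, including pure hard spheres and Lennard-Jones in $\mathbb R^3$, remains open. In the plane a perturbation is unavoidable, since all Gibbs states of hard disks are translation invariant [Ri].

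### Method

The idea comes from Shinoda [Sh], who builds on Israel [Is]. She takes a nearly optimal measure spread over an arc of ergodic measures. The Bishop–Phelps theorem gives a small perturbation with an exact optimizer close to it in the *dual norm*. That norm is total variation on ergodic decompositions, so uncountably many ergodic optimizers survive.

We norm radial potentials by $\|\hat w\|_\infty$. The dual norm is then total variation on radially averaged diffraction measures, that is, on powder patterns. Closeness in this norm preserves the mass on the sharp diffraction rings of a trial crystal.

Section 3 proves a one-sided version of the perturbation argument that controls all optimizers at all low temperatures simultaneously. Section 4 shows that sharp rings force an ergodic, locally crystalline state to be a single crystal.

## 2. Preliminaries

For a function $f$ on $X$ put $U_xf(\omega)=f(\omega-x)$. Given $\mu\in\mathcal M$, Stone's theorem gives $U_x=\int e^{ik\cdot x}\Pi(dk)$ on $L^2(\mu)$. We write $\nabla$ for the generator.

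For Schwartz $\varphi$, the function $f_\varphi(\omega)=\varphi*\omega(0)$ is continuous on $X$, and $\nabla f_\varphi=f_{\nabla\varphi}$. The *diffraction measure* $S_\mu$ is defined by
$$\|\Pi(A)f_\varphi\|_2^2=\int_A|\hat\varphi|^2\,dS_\mu .$$

For standard $u$, put $e_u(\mu)=\frac12\mathbb E\sum_{x\ne y}\chi(x)u(x-y)$, where $\chi\in C_c$ has integral 1. Both $e_u$ and $\rho$ are continuous and affine. If $u$ is also Schwartz, then
$$\int\hat u\,dS_\mu=2e_u(\mu)+u(0)\rho(\mu).\tag{2}$$
The map $\mu\mapsto S_\mu$ is vaguely continuous, and $S_\mu(B_K)\le C_K$ on $\mathcal M$.

For each $k$, the ergodic theorem shows that
$$c_k(\omega)=\lim_n|Q_n|^{-1}\sum_{y\in\omega\cap Q_n}e^{-ik\cdot y}$$
exists almost surely and that $\mathbb E|c_k|^2=S_\mu(\{k\})$. We have $c_k(\omega+u)=e^{-ik\cdot u}c_k(\omega)$. Call a function *asymptotic* if changing finitely many particles does not affect it. Each $c_k$ is asymptotic.

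Let $I(\mu)\in[0,\infty]$ be the specific relative entropy with respect to the unit Poisson process. It is affine and lower semicontinuous [GZ]. For $\theta=(T,\lambda)$ put
$$F_\theta=e_v-\lambda\rho+TI .$$

For finite $\omega\in X$, Plancherel's theorem and the hard core give $\int_{B_K}|\sum_{y\in\omega}e^{-ik\cdot y}|^2dk\le C|\omega|$. Hence, for Schwartz $u$ with $\operatorname{supp}\hat u\subset B_K$,
$$\Big|\sum_{x\ne y}u(x-y)\Big|\le C\|\hat u\|_\infty|\omega|,\qquad\int|u*\omega|^2\le C\|\hat u\|_\infty^2|\omega|,\tag{3}$$
where $C$ depends only on $K$ and $d$.

For a tail $w$, the series $e_w=\sum_je_{w_j}$ converges uniformly on $\mathcal M$, by (2). An *equilibrium state* of $v+w$ is a minimizer of $F_\theta+e_w$. This functional is affine and lower semicontinuous, so it commutes with ergodic decomposition. Thus almost every ergodic component of an equilibrium state is an equilibrium state.

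**Lemma 4.** Every bulk limit $\mu$ is an equilibrium state and is Gibbs. Conditioning a Gibbs state on an asymptotic function gives Gibbs states almost surely.

*Proof.* Work along a subsequence with $\bar P_n\to\mu$. For every $\nu\in\mathcal M$,
$$|Q_n|^{-1}\mathbb E_{P_n}H\to(e_v+e_w)(\mu),\qquad |Q_n|^{-1}\mathbb E_\nu H(\omega\cap Q_n)\to(e_v+e_w)(\nu).$$
For a partial sum of $w$ this follows from absolute summability. The remainder is uniformly small by (3).

Superadditivity, convexity and lower semicontinuity of relative entropy give the standard bound $I(\mu)\le\liminf|Q_n|^{-1}\operatorname{Ent}(P_n\mid\text{Poisson})$. The measure $P_n$ minimizes the finite-volume free energy. Comparing it with the restriction of $\nu$ to $Q_n$ shows that $\mu$ is an equilibrium state.

Next, under every $\bar P_n$ and every stationary state,
$$\mathbb E\sup_{B_r}|w_j*\omega|^2\le C_r\|\hat w_j\|^2_\infty .$$
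To see this, apply (3) or $S_\mu(B_K)\le C_K$ to the derivatives of $w_j$, and use Sobolev's inequality. So $W_\omega$ converges almost surely. Its partial sums are continuous in $\omega$, so the pair $(\omega,W_\omega)$ converges in law in $X\times C(\mathbb R^d)$.

The measure $P_n$ satisfies (1) with $x$ restricted to $Q_n$. Test its translates with $g(x,\omega)\zeta(W_\omega(x))$, where $g\in C_c(\mathbb R^d\times X)$ and $\zeta\in C_c(\mathbb R)$ are nonnegative. Both sides are expectations of bounded continuous functions of $(\omega,W_\omega)$, because $\{x:\operatorname{dist}(x,\omega)=1\}$ is Lebesgue null. The boundary matters only with probability $o(1)$. Let $n\to\infty$ and then $\zeta\uparrow1$ to obtain (1).

For the last assertion, multiply $g$ in (1) by bounded functions of the asymptotic variable, and use a countable determining family of $g$. ∎

## 3. A uniform perturbation theorem

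Let $Z$ be a finite union of spheres centred at $0$, with radius zero allowed. Put $m(\mu)=S_\mu(Z)$. This functional is only upper semicontinuous. The next result imitates the reward $-tm$ by a decaying pair potential.

**Proposition 5.** Let $v$ be standard, $\lambda_0\in\mathbb R$, $0<t\le\varepsilon/2$ and $\eta>0$. There is an $\varepsilon$-tail $w$ such that, for all $0<T\le1$ and $|\lambda-\lambda_0|\le1$, every equilibrium state $\mu$ of $v+w$ satisfies
$$F_\theta(\mu)-tm(\mu)\le\inf_{\mathcal M}(F_\theta-tm)+\eta .$$

We first need states of finite entropy. Suppose the points of a configuration in $X$ are displaced independently and uniformly in balls of a fixed radius less than $1/2$. The balls are disjoint, so the resulting law in $Q_n$ has density at most $e^{C|Q_n|}$ with respect to Poisson. Stationary states obtained in this way therefore have $I<\infty$.

**Lemma 6.** For each $\mu\in\mathcal M$ there are $\mu_l\to\mu$ in $\mathcal M$ with $I(\mu_l)<\infty$ and $m(\mu_l)\to m(\mu)$.

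*Proof.* Take an independent, uniformly shifted grid of cubes of side $l$. Delete the particles within distance 2 of the faces. Dilate the contents of each cube about its centre by $1+l^{-2}$. Then displace each particle independently and uniformly by at most $l^{-2}/2$.

For large $l$, the result $\omega_l$ lies in $X$ and its law $\mu_l$ has finite entropy. The pair $(\omega,\omega_l)$ is jointly stationary, and $\|f_\varphi(\omega)-f_\varphi(\omega_l)\|_2\to0$ for each Schwartz $\varphi$. Hence $\mu_l\to\mu$.

If $\hat\varphi=1$ on $Z$, then $m^{1/2}=\|\Pi(Z)f_\varphi\|_2$. The spectral projection of the joint system is a contraction, so $m(\mu_l)\to m(\mu)$. ∎

*Proof of Proposition 5.* Let $\psi$ be smooth and nonincreasing on $[0,\infty)$, equal to 1 near 0 and to 0 on $[1,\infty)$. For large $n$ define a radial Schwartz function $u_n$ by
$$\hat u_n(k)=\psi(n\operatorname{dist}(k,Z)).$$
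The functionals $m_n(\mu)=\int\hat u_n\,dS_\mu$ are continuous and decrease to $m$. Put $\Theta=(0,1]\times[\lambda_0-2,\lambda_0+2]$.

**Step 1: uniform convergence of infima.** We claim that for continuous $R:\mathcal M\to\mathbb R$ and $s>0$,
$$\inf(F_\theta-R-sm_n)\longrightarrow\inf(F_\theta-R-sm)\quad\text{uniformly on }\Theta.\tag{4}$$
Otherwise, along a subsequence, there are $\gamma>0$, $\theta_n\to\theta=(T,\lambda)$ and $\mu_n\to\mu$ with
$$(F_{\theta_n}-R-sm_n)(\mu_n)\le\inf(F_{\theta_n}-R-sm)-\gamma .$$
Monotonicity and continuity of the $m_n$ give $\limsup m_n(\mu_n)\le m(\mu)$. Interpreting $TI$ as $0$ when $T=0$, we obtain
$$(F_\theta-R-sm)(\mu)\le(F_\theta-R-sm)(\nu)-\gamma\quad\text{whenever }I(\nu)<\infty .$$
If $T>0$, then $I(\mu)<\infty$, and $\nu=\mu$ gives a contradiction. If $T=0$, Lemma 6 gives one.

**Step 2: decay.** Put $q_n(x)=(1+|x|)^{(d+1)/2}|u_n(x)|$. The standard Bessel estimate bounds the Fourier transform of $1_{B_r}$ by $C(1+|x|)^{-(d+1)/2}$, uniformly for bounded $r$. Each superlevel set of $\hat u_n$ is a union of boundedly many shells. Integrating over levels gives $q_n\le C$.

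Each $q_n$ vanishes at infinity. Also $q_n\to0$ locally uniformly, because $\|\hat u_n\|_1\to0$. We can therefore choose an infinite index set $\mathcal N$ such that its $j$-th function $q_n$ is at most $2^{-j}$ outside an annulus, and these annuli are disjoint. Then
$$\sum_{n\in\mathcal N}q_n\le C+1.\tag{5}$$

**Step 3: choice of the ranges.** Fix weights $t_j>0$ with $\sum_{j\ge1}t_j=t$. Write
$$s_i=\sum_{j\ge i}t_j,\qquad R_i=\sum_{j<i}t_jm_{n_j},\qquad \eta_i=2^{-i-1}t_{i+1}\eta/t .$$
Using (4), choose $n_1<n_2<\cdots$ in $\mathcal N$ successively so that, for all $\theta\in\Theta$,
$$\inf(F_\theta-R_i-s_im)\le\inf(F_\theta-R_i-s_im_{n_i})+\eta_i .$$

Let $\mu$ minimize $\Phi_\theta=F_\theta-\sum_jt_jm_{n_j}$. Since $\Phi_\theta\le F_\theta-R_i-s_im$, we have
$$\Phi_\theta(\mu)\le(F_\theta-R_i-s_im_{n_i})(\mu)+\eta_i .$$
Equivalently, $\sum_{j>i}t_j(m_{n_i}-m_{n_j})(\mu)\le\eta_i$. All terms are nonnegative, so
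$$(m_{n_i}-m_{n_{i+1}})(\mu)\le2^{-i-1}\eta/t.$$
Summing over $i$ gives $t(m_{n_1}-m)(\mu)\le\eta/2$. Therefore
$$(F_\theta-tm)(\mu)\le\Phi_\theta(\mu)+\eta/2\le\inf(F_\theta-tm)+\eta/2.\tag{6}$$

**Step 4: the potential.** Put $w=-2\sum_jt_ju_{n_j}$. By (5),
$$|w(x)|\le2(C+1)(\max_jt_j)(1+|x|)^{-(d+1)/2}.$$
Choose the weights in Step 3 with $\max_jt_j$ so small that $w$ is an $\varepsilon$-tail and $|w(0)|\le\min(1,\eta/\rho_{\max})$.

By (2), $F_{(T,\lambda)}+e_w=\Phi_{(T,\lambda+w(0)/2)}$. Apply (6) at this shifted parameter. Shifting back costs at most $|w(0)|\rho_{\max}/2\le\eta/2$. ∎

## 4. Sharp rings force a single crystal

Let $\Lambda\in X$ be a lattice of density $\rho_0$. Let $\Lambda^*=\{k:k\cdot\Lambda\subset2\pi\mathbb Z\}$, and let
$$\Sigma=\{k:|k|=|G|\text{ for some }G\in\Lambda^*\}.$$

**Theorem 7.** For each $\varepsilon\in(0,1/6)$ there are $K<\infty$, $\delta>0$ and an open neighbourhood $\mathcal U$ of $\mathcal G(\Lambda)$ with the following property. Suppose $\mu\in\mathcal U$ is ergodic, $1\le a<1+\delta$, and
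$$S_\mu(B_K\setminus a^{-1}\Sigma)<\delta .$$
Then $\mu$ is the uniform average of the translates of an $(L,\varepsilon)$-crystal, with $L$ congruent to $a\Lambda$. These translates are the conditional laws of $\mu$ given an asymptotic function.

The proof uses the Riesz transforms $\mathcal R=\int_{k\ne0}\frac k{|k|}\Pi(dk)$.

**Lemma 8.** Let $J,J':X\to\mathbb C^d$ satisfy $\|J\|_\infty\le A$ and $\|J-J'\|_1\le\beta$. Suppose $x\mapsto U_xJ'$ is $C^1$ in $L^1(\mu)$ and $\nabla\cdot J'=0$. Then $\|\mathcal R\cdot J\|_2\le C_{A,d}\,\beta^{1/5}$.

*Proof.* Fix $\chi\in C_c^\infty$ equal to 1 near 0. Define
$$\hat\Gamma_N(k)=\frac k{|k|}\big(\chi(k/N)-\chi(Nk)\big),\qquad \mathcal T_NJ=\int\Gamma_N(x)\cdot U_{-x}J\,dx .$$
By the Mikhlin–Hörmander theorem, convolution with $\Gamma_N$ is of weak type $(1,1)$ and bounded on $L^4$, uniformly in $N$.

By Calderón's transference principle [Ca], the same bounds hold for $\mathcal T_N$. Explicitly, apply the Euclidean inequalities to $x\mapsto1_{Q_n}(x)J(\omega-x)$, take expectations, divide by $|Q_n|$ and let $n\to\infty$.

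The kernel $\Gamma_N$ is the gradient of a Schwartz function, so $\mathcal T_NJ'=0$. Thus $g=\mathcal T_NJ$ satisfies $\mu(|g|>s)\le C\beta/s$ and $\|g\|_4\le CA$. It follows that
$$\|g\|_2^2\le s^2+CA^2(\beta/s)^{1/2}.$$
Take $s=\beta^{1/5}$ and let $N\to\infty$. ∎

*Proof of Theorem 7.* By compactness, it suffices to consider ergodic $\mu_j\to\mu_\infty\in\mathcal G(\Lambda)$ and $1\le a_j\to1$ such that
$$S_{\mu_j}(B_K\setminus a_j^{-1}\Sigma)\to0\quad\text{for every }K,\tag{7}$$
and to prove the conclusion for large $j$. Norms, expectations and operators below refer to $\mu_j$, and limits are taken as $j\to\infty$. By ergodicity, $\Pi(\{0\})$ is the expectation.

**Step 1: a conservation law.** Suppose $\hat\varphi,\hat\varphi'\in C_c^\infty$ have supports that meet $\Sigma$ only in one common sphere $|k|=\kappa$. For $z\in\mathbb R^d$ put
$$J^z=\overline{f_\varphi}\;\nabla U_zf_{\varphi'}-(U_zf_{\varphi'})\,\nabla\overline{f_\varphi}.$$
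We claim that
$$\sup_z\|\mathcal R\cdot J^z\|_2\to0.\tag{8}$$

Let $h,h'$ be the spectral projections of $f_\varphi,f_{\varphi'}$ onto the sphere $|k|=\kappa/a_j$. By (7), the differences $f_\varphi-h$ and $f_{\varphi'}-h'$ tend to zero in $L^2$, as do their gradients. Replacing $f_\varphi,f_{\varphi'}$ by $h,h'$ therefore changes $J^z$ by $o(1)$ in $L^1$, uniformly in $z$.

The new current is divergence free, because $\bar h$ and $U_zh'$ solve the same equation $\Delta f=-(\kappa/a_j)^2f$. Since $J^z$ is uniformly bounded, Lemma 8 gives (8).

**Step 2: there is only one orientation.** Let $\mathcal L\subset X$ be the compact set of configurations $L+u$, with $L$ an orthogonal image of $\Lambda$. Call a continuous function $J:\mathcal L\to\mathbb C^d$ *conserved* if $\|\mathcal R\cdot\tilde J\|_2\to0$ for a continuous extension $\tilde J$ to $X$. Since
$$\limsup_j\|\mathcal R\cdot\tilde J\|_2\le\limsup_j\|\tilde J\|_2\le\sup_{\mathcal L}|J|,$$
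the choice of extension is irrelevant, and the conserved functions form a closed linear space.

For Schwartz $g$, Poisson summation gives
$$J_g(L+u):=\sum_{y\in L}\nabla g(y)=i\rho_0\sum_{k\in L^*}k\,\hat g(k).$$
We claim that $J_g$ is conserved. By approximation and a partition of unity, we may assume that $\hat g$ is supported in the interior of a small ball. We take this ball to meet at most one sphere of $\Sigma$ and to contain at most one point of any $L^*$. Choose $\hat\varphi$ supported in the ball and equal to 1 on $\operatorname{supp}\hat g$, and put $\varphi'=g$. Since
$$f_\varphi(L+u)=\rho_0\sum_{k\in L^*}\hat\varphi(k)e^{-ik\cdot u},\tag{9}$$
we get $J^0=2\rho_0J_g$ on $\mathcal L$. The claim follows from (8).

Choose $r$, not the length of a lattice vector, such that $\Lambda\cap B_r$ generates $\Lambda$. Let $\chi\in C_c^\infty$ be radial, equal to 1 near the lattice spheres of radius less than $r$ and to 0 near the others. For $g(y)=\chi(y)(\xi\cdot y)^{n+1}/(n+1)$ we find
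$$J_g=\xi M_\xi,\qquad M_\xi(L+u)=\sum_{y\in L\cap B_r}(\xi\cdot y)^n .$$
Extend the coefficients of the polynomial $\xi\mapsto M_\xi$ continuously to $X$. By bounded convergence,
$$\int_{|\xi|=1}\|(\xi\cdot\mathcal R)M_\xi\|_2^2\,d\xi\to0 .$$

By compactness there is $\gamma_n>0$ such that, for every unit vector $q$ and every complex homogeneous polynomial $P$ of degree $n$,
$$\int_{|\xi|=1}|\xi\cdot q|^2|P(\xi)|^2d\xi\ge\gamma_n\int_{|\xi|=1}|P(\xi)|^2d\xi .$$
Integrate this inequality, with $q=k/|k|$, against the positive matrix-valued spectral measure of the coefficients of $M$. This gives
$$\gamma_n\int_{|\xi|=1}\operatorname{Var}(M_\xi)\,d\xi\le\int_{|\xi|=1}\|(\xi\cdot\mathcal R)M_\xi\|_2^2\,d\xi\to0 .$$

So all moments of the finite set $L\cap B_r$ are $\mu_\infty$-almost surely constant. Hence $L$ is almost surely constant. After an orthogonal change of coordinates, $\mu_\infty$ is carried by the translates of $\Lambda$.

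**Step 3: phases are coherent at every distance.** For $G\in\Lambda^*$ choose $\hat\varphi_G$ supported in a small ball about $G$, with $\hat\varphi_G(G)=1/\rho_0$. Put
$$A_G=f_{\varphi_G},\qquad b_G=b_G^z=\overline{A_G}\,U_zA_G .$$
By (9), $A_G(\Lambda+u)=e^{-iG\cdot u}$.

Write $\approx$ for equality up to an error that tends to zero in $L^2$, uniformly in $z$. All $o(1)$ terms in this step are also uniform in $z$. Continuous functions that agree on the translates of $\Lambda$ are equal in this sense. Stationarity and boundedness therefore give
$$|b_G|\approx1,\qquad b_G\overline{b_{G'}}\approx b_{G-G'}.$$
Likewise $J^z\approx2iG\,b_G$ when $\varphi=\varphi'=\varphi_G$. So (8) yields
$$(G\cdot\mathcal R)\,b_G\approx0.\tag{10}$$

Fix a basis $G_1,\dots,G_d$ of $\Lambda^*$ and an integer $N\ge5$. Let
$$\mathcal C=\Big\{\sum_in_iG_i:\ n_i\in\{1,\dots,N\}\Big\}.$$
An affine hyperplane contains at most $N^{d-1}$ points of $\mathcal C$. Consider the cones
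$$D_G=\{k\ne0:|G\cdot k|\le\gamma|k|\}.$$
By compactness of the sphere we can fix $\gamma>0$ such that, for each $G'\in\mathcal C$, every $k$ lies in at most $N^{d-1}$ of the cones $D_{G-G'}$, $G\in\mathcal C$.

By (10), $b_G-\mathbb Eb_G\approx\Pi(D_G)b_G$. Apply Cauchy–Schwarz on each cell of the partition generated by the cones. For every unit vector $\alpha\in\mathbb C^{\mathcal C}$ this gives
$$\operatorname{Var}\Big(\sum_{G\in\mathcal C}\alpha_Gb_{G-G'}\Big)\le N^{d-1}+o(1).$$
Put $Y=\sum_G\alpha_Gb_G$. The sum inside the variance is $\approx Y\overline{b_{G'}}$, so
$$\|Y\|_2^2-|\langle Y,b_{G'}\rangle|^2\le N^{d-1}+o(1).\tag{11}$$

Let $N^d\ell(z)$ be the largest eigenvalue of the Gram matrix of $(b_G^z)_{G\in\mathcal C}$. Choose $\alpha$ to maximize $\|Y\|_2$. Then
$$\|Y\|_2^2=N^d\ell,\qquad\sum_{G'\in\mathcal C}|\langle Y,b_{G'}\rangle|^2=N^{2d}\ell^2.$$
Averaging (11) over $G'$ gives the dichotomy
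$$\ell(z)\,(1-\ell(z))\le1/N+o(1).\tag{12}$$

For large $j$, this excludes the value $\ell(z)=1/2$ at every $z$. The function $\ell$ is continuous on $\mathbb R^d$, and $\ell(0)\to1$ because $b_G^0\approx1$. Hence $\ell>1/2$ everywhere, and (12) gives $\ell\ge1-2/N-o(1)$.

Let $\delta_G$ be the squared distance from $b_G$ to the line $\mathbb CY$. Its average over $\mathcal C$ is $1-\ell+o(1)\le2/N+o(1)$. Fix $i$. At least half of the points $G\in\mathcal C$ have $G+G_i\in\mathcal C$. So one such pair satisfies $\delta_G+\delta_{G+G_i}\le8/N+o(1)$. Splitting both vectors along $\mathbb CY$ and its orthogonal complement gives
$$|\langle b_{G+G_i},b_G\rangle|\ge1-12/N-o(1).$$
The left side is $|\mathbb Eb_{G_i}|+o(1)$. Since $N$ is arbitrary,
$$\inf_z|\langle U_zA_{G_i},A_{G_i}\rangle|\to1.\tag{13}$$

**Step 4: the crystal.** The spectral measure of $A_{G_i}$ has total mass $1+o(1)$. By (13) and Wiener's theorem, the sum of the squared masses of its atoms tends to 1. So it has an atom $k_i=k_i(j)$ of mass $1-o(1)$. Since $\nabla A_{G_i}\approx iG_iA_{G_i}$, we have $k_i\to G_i$. Consequently
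$$S_{\mu_j}(\{k_i\})\to\rho_0^2 .$$

Let $L$ be the lattice whose dual has basis $k_1,\dots,k_d$. By ergodicity, $|c_{k_i}|^2=S_{\mu_j}(\{k_i\})$ almost surely. Define $\tau(\omega)\in\mathbb R^d/L$ by
$$c_{k_i}=|c_{k_i}|\,e^{-ik_i\cdot\tau},\qquad i=1,\dots,d.$$
The function $\tau$ is asymptotic, and $\tau(\omega+u)=\tau(\omega)+u$. Hence $\tau$ is uniformly distributed. By uniqueness of disintegration and Fubini's theorem, the conditional laws given $\tau$ are the translates of one $L$-invariant state $\nu$, under which $\tau=0$.

Let $\varrho$ be the intensity measure of $\nu$ on $\mathbb R^d/L$. For $k\in L^*$,
$$\int e^{-ik\cdot y}\varrho(dy)=\operatorname{covol}(L)\,\mathbb E_\nu c_k .$$
The right side tends to 1 for $k=0,k_1,\dots,k_d$. So $\varrho$ has total mass $1+o(1)$, and
$$\sum_i\int(1-\cos k_i\cdot y)\,\varrho(dy)\to0.$$
Thus $\varrho$ concentrates at 0.

It follows that $S_{\mu_j}(\{k_i+k_l\})\ge|\mathbb E_\nu c_{k_i+k_l}|^2\to\rho_0^2$. By (7), the atoms $k_i$ and $k_i+k_l$ lie on $a_j^{-1}\Sigma$ for large $j$. The radii of $\Sigma$ are discrete, so
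$$a_j|k_i|=|G_i|,\qquad a_j|k_i+k_l|=|G_i+G_l|.$$
The bases $(a_jk_i)$ and $(G_i)$ therefore have the same Gram matrix, and $L$ is congruent to $a_j\Lambda$.

Finally, $B_\varepsilon$ holds at most one particle. The concentration of $\varrho$ thus makes $\nu$ an $(L,\varepsilon)$-crystal for large $j$. ∎

## 5. Proofs of the main results

Put $D=e_v-\lambda_0\rho-\min_{\mathcal M}(e_v-\lambda_0\rho)\ge0$. Let $w$ be given by Proposition 5, and let $T_0\le1$. For $0<T\le T_0$ and $|\lambda-\lambda_0|\le T_0$, every equilibrium state $\mu$ and every $\mu'\in\mathcal M$ satisfy
$$D(\mu)-tm(\mu)\le D(\mu')-tm(\mu')+T_0\big(I(\mu')+\rho_{\max}\big)+\eta.\tag{14}$$

### Proof of Theorem 1

Take $K,\delta,\mathcal U$ from Theorem 7. On $\mathcal G(\Lambda)$ we have
$$S_\mu(B_K)=s_*:=\rho_0^2\,\#(\Lambda^*\cap B_K).$$
By upper semicontinuity, we may shrink $\mathcal U$ so that $S_\mu(B_K)<s_*+\delta/2$ on $\mathcal U$. By compactness and the hypothesis, there is $g>0$ with $D\ge g$ outside $\mathcal U$. Choose $t,\eta>0$ with
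$$t\le\varepsilon/2,\qquad tC_K<g/2,\qquad3\eta<\min(g/2,\,t\delta/2).$$

For $a>1$ close to 1, define a trial state $\mu_a$ as follows. Shift $a\Lambda$ uniformly, then displace its points independently and uniformly in $B_{(a-1)/2}$. This state lies in $\mathcal M$ and has finite entropy. As $a\downarrow1$, we have $D(\mu_a)\to0$ and $S_{\mu_a}(\{G/a\})\to\rho_0^2$ for each $G\in\Lambda^*$.

We can therefore fix $a<1+\min(\delta,\varepsilon)$ such that, with $Z=B_K\cap a^{-1}\Sigma$,
$$D(\mu_a)-tm(\mu_a)\le-ts_*+\eta .$$
Take $w$ from Proposition 5 for this $Z$. Choose $T_0\le 1$ with $T_0(I(\mu_a)+\rho_{\max})\le\eta$. By (14), every equilibrium state satisfies
$$D(\mu)-tm(\mu)\le-ts_*+3\eta .$$

This gives $D(\mu)<g$, so $\mu\in\mathcal U$. It also gives $m(\mu)>s_*-\delta/2$. Hence $S_\mu(B_K\setminus a^{-1}\Sigma)<\delta$, and Theorem 7 applies to every ergodic equilibrium state.

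By Lemma 4, a bulk limit is an equilibrium state and is Gibbs. Its ergodic components are obtained by conditioning on the limiting empirical measure, which is asymptotic. So almost every component is a Gibbs equilibrium state. Theorem 7 and Lemma 4 decompose each such component into translated crystals that are Gibbs.

Finally, the diffraction measure of such a component has an atom away from 0, and only countably many atoms. Its rotations therefore give uncountably many distinct ergodic Gibbs states. ∎

### Proof of Corollary 2

By the sphere-packing theorems [FT, Ha, Vi, CK], every $\omega\in X$ has upper density at most $\rho_0$. We have $v\ge0$, and $v$ vanishes on $\Lambda$ because $\sqrt p\,\Lambda$ is an even lattice. So every state in $\mathcal G(\Lambda)$ is a ground state.

Conversely, under any ground state, almost surely $\omega$ has density $\rho_0$ and $p|x-y|^2\in2\mathbb Z$ for all $x,y\in\omega$. Let $L$ be the group generated by $\omega-\omega$. By polarization, $\sqrt p\,L$ is an even lattice. A coset of $L$ contains $\omega$, so $L$ has full rank and density at least $\rho_0$.

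In fact its density equals $\rho_0$. For $d=2,3,8$ this holds because $L\in X$. For $d=24$ it holds because the integral lattice $2L$ has covolume at least 1. The unoccupied sites of the coset thus form a stationary point process of intensity zero. Hence $\omega$ is the whole coset.

For $d=2,3$, the densest lattice packing is unique, by Lagrange and Gauss. For $d=8$, the lattice $\sqrt2L$ is even and unimodular, so it is $E_8$. For $d=24$, the lattice $2L$ is even and unimodular with no vector of squared length 2, so it is the Leech lattice. See [CS] for these classifications. ∎

### Proof of Theorem 3

Let $\mu_*$ be a ground state. Its density $\rho_*$ is positive by hypothesis. Put $t=\varepsilon/2$.

Dilate a sample of $\mu_*$ by $1+s\sqrt d$. Then move each particle to the nearest point of an independent, uniformly shifted copy of $s\mathbb Z^d$. The resulting state $\mu_s$ lies in $\mathcal M$ and tends to $\mu_*$ as $s\to0$.

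At $k=(2\pi/s,0,\dots,0)$ we have $|c_k|=c_0$ almost surely. With $Z=\{|k|=2\pi/s\}$, this gives $m(\mu_s)\ge\rho(\mu_s)^2$. Fix $s$ so small that $D(\mu_s)-tm(\mu_s)<0$. By Lemma 6, some state $\mu'$ of finite entropy satisfies the same strict inequality. Take $\eta$ and $T_0$ small in (14). Then every equilibrium state, and so every bulk limit $\mu$, has $m(\mu)>0$.

With $u_n$ as in Section 3, the functions $f_{u_n}$ converge in $L^2(\mu)$ to a real function $h$. It has spectrum in $Z$, and $\mathbb Eh^2=m(\mu)>0$. Pass to an almost surely convergent subsequence and put $A=\{\limsup f_{u_n}>0\}$. Since $\|u_n\|_\infty\to0$, the function $1_A$ is asymptotic.

Because $0\notin Z$, the function $h$ is orthogonal to all invariant functions. In particular $\mathbb Eh=0$, so $\mathbb E[h1_A]>0$. Hence $\mu(A)>0$, and $1_A$ is not invariant. Thus $\mu(\cdot\mid A)$ is not stationary. It is Gibbs by Lemma 4. ∎
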